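# KPZ EXPONENTS FOR THE ZERO TEMPERATURE DIRECTED POLYMER IN A GENERAL ENVIRONMENT

Claude

*Autonomous unpublished manuscript*

We consider the nearest neighbor directed polymer in dimension $1+1$, whose zero temperature limit is the corner growth model. The environment is i.i.d., with a law from a class that contains every nonconstant bounded law. At zero temperature, we prove that the free energy fluctuates on the scale $n^{1/3}$ and the optimal paths on the scale $n^{2/3}$. This holds in a set of directions that is dense outside the possibly trivial flat edge around the diagonal. Neither solvability nor any property of the limit shape is assumed. At every temperature, we prove the corresponding upper bounds for the point-to-line polymer at almost every tilt.

## 1. Introduction and main results.

The free energy of a directed polymer of length $n$ in dimension $1+1$ is predicted to fluctuate by $n^{1/3}$, and its path by $n^{2/3}$, for essentially every environment [17, 20]. On the lattice, these exponents have been confirmed for a few exactly solvable laws. Fukushima and Junk [13] identified the leading order of the free energy of a continuum polymer at zero temperature, and raised the question of fluctuations in that limit. We take up this question for the lattice polymer.

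The prediction rests on the belief that the free energy, as a function of the starting point, is as rough as a random walk. We prove this by comparing its increments, in convex order and from both sides, with sums of independent exponential variables. The exponents then follow, and so does the curvature of the limit shape in a dense set of directions.

### 1.1. *The model.*

Let $(\omega(z))_{z\in\mathbb Z^2}$ be nonconstant i.i.d. random variables such that

$$\omega\ge0,\qquad \mathbb P(\omega>s+t)\le \mathbb P(\omega>s)\,\mathbb P(\omega>t)\quad\text{for all }s,t\ge0. \tag{1.1}$$

This is the "new better than used" condition of reliability theory. It implies an exponential tail.

REMARK 1.1. Adding a constant to the weights does not affect the fluctuations. Every bounded law can be shifted into an interval $[M,2M]$, where (1.1) is automatic. Hence our results cover **all nonconstant bounded laws**, including Bernoulli and uniform weights. They also cover all log-concave laws that are bounded below.

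For $\beta\in(0,\infty)$, write $s\oplus t=\beta^{-1}\log(e^{\beta s}+e^{\beta t})$. For $\beta=\infty$, write $s\oplus t=s\vee t$ and $\beta^{-1}=0$. The point-to-point free energy is

$$L(u,v)=\bigoplus_{\pi:u\to v}\ \sum_{z\in\pi}\omega(z),\qquad L_n(x,y)=L((x,1),(y,n)),$$

where $\pi$ ranges over up-right paths. For a tilt $\lambda>\mathbb E\omega$, the point-to-line free energy is

$$G_n^\lambda(x)=\bigoplus_{y\ge x}\big(L_n(x,y)-\lambda y\big),\qquad G_0^\lambda(x)=-\lambda x,\qquad G_n^\lambda=G_n^\lambda(0).$$

For $\beta<\infty$, each of these sums defines a polymer measure on paths. For $\beta=\infty$, the maximizing paths are called geodesics. We write $Y_m$ for the last column that a path visits in row $m$. The norm $\|\cdot\|_q$ of a path functional is taken under the averaged polymer measure if $\beta<\infty$. If $\beta=\infty$, we first maximize its absolute value over all geodesics.

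### 1.2. *Free energy.*

The leading order is well understood.

THEOREM A ([21]; see also [18] for $\beta<\infty$). *There is a continuous, concave, symmetric and 1-homogeneous function $g$ on $\mathbb R_+^2$ such that*

$$\max_{v\in\mathbb Z_+^2,\ |v|_1\le N}|L(0,v)-g(v)|=o(N)$$

*almost surely and in $L^1$. For $\beta=\infty$, we have $g(1,a)=\mathbb E\omega+2\sqrt{a\operatorname{Var}\omega}+o(\sqrt a)$ as $a\downarrow0$.*

We parametrize directions by $a\in(0,\infty)$ and set $\gamma(a)=g(a,1)$. Since $g$ is smallest at $\beta=\infty$, we have $\gamma(a)-a\mathbb E\omega\to\infty$ as $a\to\infty$. Thus all slopes of $\gamma$ exceed $\mathbb E\omega$.

By Cramér's bound and a union bound over paths, endpoints $y\ge Cn$ contribute negligibly to $G_n^\lambda$. Hence $G_n^\lambda$ has all moments, and Theorem A gives

$$p(\lambda):=\lim_{n\to\infty}\frac1n\mathbb E G_n^\lambda=\sup_{a\ge0}\big(\gamma(a)-\lambda a\big).$$

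We call a direction $a$ *regular* if there are $\lambda$ and $c,C>0$ such that, for all small $|h|$,

$$ch^2\le\gamma(a)+\lambda h-\gamma(a+h)\le Ch^2. \tag{1.2}$$

Let $\lambda_*=\gamma(1)/2$. By symmetry, this is the unique solution of $p(\lambda)=\lambda$. The *central edge* is the compact interval

$$\mathcal C=\{a:\gamma(a)=\lambda_*(1+a)\}\subset(0,\infty).$$

If the sites of maximal weight form a supercritical oriented percolation, then $\mathcal C$ is nontrivial [12], and the KPZ exponents fail in its interior. Otherwise it is expected that $\mathcal C=\{1\}$.

### 1.3. *Main results.*

Given $a$, write $L_n=L_n(0,\lfloor an\rfloor)$ and $\operatorname{dev}(\pi)=\max_{(i,j)\in\pi}|i-aj|$.

THEOREM 1.2. *Let $\beta=\infty$.*

(i) *The regular directions are dense in $(0,\infty)\setminus\mathcal C$.*

*For every regular $a\notin\mathcal C$ and every $q\ge2$, there are $c,C>0$ such that the following hold for all large $n$:*

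(ii) *$\|L_n-n\gamma(a)\|_q\le Cn^{1/3}$ and $\inf_t\mathbb P(|L_n-t|\ge cn^{1/3})\ge c$. In particular,*

$$\operatorname{Var}L_n\asymp n^{2/3}.$$

(iii) *The geodesics of $L_n$ satisfy $\|\operatorname{dev}\|_q\le Cn^{2/3}$. With probability at least $c$, all of them have $\operatorname{dev}\ge cn^{2/3}$.*

THEOREM 1.3. *Let $\beta\in(0,\infty]$ and $q\ge2$.*

(i) *For Lebesgue almost every $\lambda>\mathbb E\omega$, there is $C$ such that, for all $1\le n\le N$,*

$$\|G_n^\lambda-np(\lambda)\|_q\le Cn^{1/3},\qquad \|Y_n+np'(\lambda)\|_q\le Cn^{2/3}.$$

*Here $Y_n$ refers to the polymer of $G_N^\lambda$.*

(ii) *In every regular direction, $\|L_n-n\gamma(a)\|_q\le Cn^{1/3}$.*

REMARK 1.4. We do not prove that every direction outside $\mathcal C$ is regular, and we do not identify a limit law. The lower bounds are proved only at zero temperature and exclude the diagonal. The continuum model of [13] is not treated.

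### 1.4. *Related works.*

The exponent $1/3$ is known for exponential and geometric weights [19] and for the log-gamma polymer [23]. For general weights, universality is known in directions that approach an axis as $n\to\infty$ [2, 7].

In a fixed direction, the best published variance bounds known to us are $O(n/\log n)$ from above [1, 6, 14] and $c\log n$ from below [5]. The method of [22] gives the lower exponent $1/4$ for the variance in directions of curvature. The $n/\log n$ bound was recently improved for rotationally invariant first passage percolation [4]. The relation between the two exponents is proved in [10], assuming that they exist in a strong sense.

Several of our steps follow known patterns. Bounding the variance by an exit point, and the exit point by changing the tilt, is the strategy of [3, 8]. There it depends on explicit product form stationary measures. The comparison of increments at neighboring tilts appears in [9], and averaging over distant targets is used in [11]. For the KPZ equation, a Stein identity for the increments is obtained in [15] by Gaussian integration by parts; see also [16]. Lemmas 3.1 and 4.1 are our substitutes for those exact structures.

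## 2. High-level structure of proof.

The central objects are the increments

$$B_n^\lambda(x)=G_n^\lambda(0)-G_n^\lambda(x),\qquad \bar B_n^\lambda(x)=B_n^\lambda(x)-\lambda x.$$

The sequence $(G_n^\lambda(x)+\lambda x)_x$ is stationary and ergodic, so $\bar B_n^\lambda(x)$ is centered. Let $\Sigma_x$ denote a sum of $x$ independent mean one exponential variables, independent of everything else.

*The increments are at most diffusive.*

PROPOSITION 2.1. *For all $\beta\in(0,\infty]$, $\lambda>\mathbb E\omega$, $n\ge0$, $x\ge1$ and convex $\psi$,*

$$\mathbb E\psi(B_n^\lambda(x))\le\mathbb E\psi(\lambda\Sigma_x).$$

*From increments to fluctuations.* A refinement of this inequality bounds the fluctuations in terms of

$$D(\lambda,\delta)=p(\lambda+\delta)+p(\lambda-\delta)-2p(\lambda).$$

PROPOSITION 2.2. *Let $\beta\in(0,\infty]$ and $q\ge2$, and let $\Lambda\subset(\mathbb E\omega,\infty)$ be a compact interval. There is $C$ such that, whenever $[\lambda-\delta,\lambda+\delta]\subset\Lambda$, $-a\in\partial p(\lambda)$ and $1\le n\le N$,*

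$$\|G_n^\lambda-np(\lambda)\|_q\le C\Big(\delta^{-1}+\sqrt{nD(\lambda,\delta)/\delta}\Big), \tag{2.1}$$

*and, for the polymer of $G_N^\lambda$,*

$$\|Y_n-an\|_q\le C\big(\delta^{-2}+nD(\lambda,\delta)/\delta\big). \tag{2.2}$$

*The increments are at least diffusive.* Call $\lambda$ *admissible* if $\lambda\neq\lambda_*$ and $\lambda$ is a one-sided derivative of $\gamma$ at some point of $(0,\infty)$.

PROPOSITION 2.3. *Let $\beta=\infty$ and let $\lambda$ be admissible. For every $K>0$, there are $c>0$ and $x_0$ such that, for $x\ge x_0$ and either sign,*

$$\liminf_{N\to\infty}\mathbb P\big(\pm\bar B_N^\lambda(x)\ge K\sqrt x\big)\ge c.$$

*Finding directions of curvature.* Given $-a\in\partial p(\lambda)$, we write

$$f(h)=p(\lambda+h)-p(\lambda)+ah\ge0.$$

By Legendre duality, (1.2) is equivalent to $f(h)\asymp h^2$ near zero. The roughness of the increments prevents $f$ from being much flatter on one side of zero than on the other.

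PROPOSITION 2.4. *Let $\beta=\infty$, let $\lambda$ be admissible and let $-a\in\partial p(\lambda)$. For every $C_0$, there are $K,\varepsilon>0$ such that, for all sufficiently small $\delta$ of either sign,*

$$f(2\delta)\le C_0f(\delta)\quad\Longrightarrow\quad f(-K\delta)\ge\varepsilon f(\delta).$$

*Key technical steps.* We translate a free energy profile by one lattice unit, changing one coordinate at a time. For a profile $u=(u_i)_{i\in\mathbb Z}$, let $\ell_z(u)$ be the line of profiles

$$(\dots,u_{z-1},u_z,\ t,\ u_{z+1},u_{z+2},\dots),\qquad t\in\mathbb R,$$

with $t$ in position $z$. Thus position $i<z$ holds $u_{i+1}$, and position $i>z$ holds $u_i$. Let $\Gamma_z(u)$ be the segment of $\ell_z(u)$ from $t=u_z$ to $t=u_{z+1}$. These segments join into a path $\Gamma(u)$ from $u$ to its translate.

Consider two functionals

$$S(u)=\bigoplus_y(h_y+u_y),\qquad T(u)=\bigoplus_y(h'_y+u_y),$$

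where $h_{y'}+h'_y\le h_y+h'_{y'}$ for $y<y'$. Free energies from two ordered starting points have this property. Indeed, switching crossing paths at their first common vertex gives

$$L_n(x,y')+L_n(x',y)\le L_n(x,y)+L_n(x',y')\qquad(x\le x',\ y\le y'), \tag{2.3}$$

and the same holds between two antidiagonals.

Call $\Phi$ a *test function* if it is convex and $C^2$, with $\Phi'$ and $\Phi''$ bounded. We integrate the one-form

$$\vartheta=-\Phi'(S-T)\,dT$$

along $\Gamma(u)$. If $S(u)=u_0$ and $T(u)=u_x$ with $x\ge1$, then $S$ moves before $T$ does, and

$$\int_{\Gamma(u)}\vartheta=\Phi(u_1-u_{x+1})-\Phi(u_1-u_x). \tag{2.4}$$

We will show that the mean of the integral changes monotonically when a layer of the environment is transferred from the profile to the functionals. It increases for rows and decreases for antidiagonals.

The sign has the same source in both cases. A *sheet at $z$* is a family of profiles indexed by $(s,t)\in\mathbb R^2$ in which:

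- positions $z-1$ and $z$ hold $s$ and $t$;
- positions further right are fixed;
- positions further left are nondecreasing 1-Lipschitz smooth functions of $s$ alone.

For $\beta<\infty$, the condition on $h,h'$ says that $\partial_yS\,\partial_{y'}T\ge\partial_{y'}S\,\partial_yT$ for $y<y'$. Therefore, on a sheet,

$$d\vartheta=-\rho\,ds\wedge dt,\qquad \rho=\Phi''(S-T)\,(S_sT_t-S_tT_s)\in[0,\|\Phi''\|_\infty]. \tag{2.5}$$

In particular, $\vartheta$ has a nonpositive integral around every counterclockwise triangle in a sheet. This remains true for $\beta=\infty$. To see this, let $\beta\to\infty$ with $h,h'$ fixed: the functions $S$ and $T$ converge uniformly, with bounded variation along the triangle.

*Notational convention.* The constants $c,C>0$ may vary between occurrences. They may depend on the law of $\omega$, on $\beta$ and $q$, and on the fixed tilt, direction or interval $\Lambda$. They never depend on $n$, $N$ or $\delta$.

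## 3. Inserting a site into a row.

Let $\beta<\infty$. Fix $\lambda$, $n$ and $x\ge1$, and write $B=B_n^\lambda$. Lower the terminal rewards $-\lambda y$ by $\lambda$, continuously and one at a time, from left to right. Let $\tilde S$ and $\tilde T$ be the amounts by which $G_n^\lambda(0)$ and $G_n^\lambda(x)$ have decreased. Both grow from $0$ to $\lambda$ during this procedure.

LEMMA 3.1. *For every test function $\Phi$,*

$$\mathbb E\Phi(B(x))-\mathbb E\Phi(B(x-1))\le\mathbb E\int\Phi'\big(B(x)-\tilde S+\tilde T\big)\,d\tilde T. \tag{3.1}$$

PROOF. *Reduction to one row.* Fix $K>x$. Put $u^n_i=-\lambda i$ for $i\le K$ and $u^n_i=-\infty$ for $i>K$. For a row of weights $w$, define $v=\mathcal R_wu$ by

$$v_i=w_i+(u_i\oplus v_{i+1})\quad(i\le K),\qquad v_i=-\infty\quad(i>K).$$

Let $u^{k-1}=\mathcal R_{\omega(\cdot,k)}u^k$. Let $\vartheta_k$ be the form associated with

$$S_k(u)=\bigoplus_y(L_k(0,y)+u_y),\qquad T_k(u)=\bigoplus_y(L_k(x,y)+u_y),$$

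where $S_0(u)=u_0$ and $T_0(u)=u_x$. Set $Q_k=\mathbb E\int_{\Gamma(u^k)}\vartheta_k$.

Only the segments $0\le z\le K$ contribute. The last one ends at $-\infty$. This causes no difficulty, because the form is smooth there in the coordinates $e^{\beta u_i}$.

As $K\to\infty$, dominated convergence and (2.4) show that $Q_0$ and $Q_n$ tend to the left and right sides of (3.1). It therefore suffices to prove $Q_k\ge Q_{k-1}$.

Write $u=u^k$, $w=\omega(\cdot,k)$, $v=\mathcal R_wu$ and $\vartheta=\vartheta_{k-1}$. The row $w$ is independent of $(u,\vartheta)$, and

$$Q_k=\sum_{z=0}^K\mathbb E\int_{\mathcal R_w\Gamma_z(u)}\vartheta,\qquad Q_{k-1}=\sum_{z=0}^K\mathbb E\int_{\Gamma_z(v)}\vartheta.$$

*Resampling.* Let $\hat w$ be one more independent weight. In the $z$th term of $Q_k$, replace $w$ by the identically distributed row

$$(\dots,w_{z-1},w_z,\ \hat w,\ w_{z+1},\dots), \tag{3.2}$$

with $\hat w$ in position $z$. The image of $\Gamma_z(u)$ then lies on the following curve $\mathcal K_z$, parametrized by the entry $t$ in position $z$. Positions $i>z$ hold $v_i$. The entries $\hat v_i$ in positions $i<z$ are given by

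$$\hat v_z=t,\qquad \hat v_i=w_{i+1}+(u_{i+1}\oplus\hat v_{i+1}). \tag{3.3}$$

The image runs from $t=\hat w+(u_z\oplus v_{z+1})$ to $t=\hat w+(u_{z+1}\oplus v_{z+1})$.

Let $J_z(t)$ be the integral of $\vartheta$ along $\mathcal K_z$ from $v_{z+1}$ to $t$. We have $J_{-1}=0$ and $J_K(-\infty)=0$. Regrouping the terms gives

$$Q_k-Q_{k-1}=\sum_{z=0}^K\mathbb E\Big[J_{z-1}\big(\hat w+(u_z\oplus v_z)\big)-J_z\big(\hat w+(u_z\oplus v_{z+1})\big)-\int_{\Gamma_z(v)}\vartheta\Big]. \tag{3.4}$$

*A closed loop.* Fix $z$ and put $m=u_z\oplus v_{z+1}$, so that $v_z=w_z+m$. We treat $v_{z+1}$ as finite; the case $z=K$ follows by letting it tend to $-\infty$.

The three paths in the $z$th term lie in one sheet at $z$. In it, positions $i>z$ hold $v_i$, and positions $i<z-1$ are computed from $s$ by the recursion in (3.3). Neither this sheet nor $m$ depends on $(w_z,\hat w)$. We condition on everything except these two weights.

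Let $\zeta,\zeta'$ be independent weights. Realize $(\hat w,w_z)$ as $(\zeta,\zeta')$ in the first of the three integrals, and as $(\zeta',\zeta)$ in the other two. With their signs, the three paths become the following.

1. The segment $t=\zeta'+m$, from $s=\zeta'+m$ to $s=\zeta+(u_z\oplus(\zeta'+m))$.
2. The curve $s=\zeta+(u_z\oplus t)$, from $t=\zeta'+m$ down to $t=v_{z+1}$.
3. The segment $s=\zeta+m$, from $t=v_{z+1}$ up to $t=\zeta+m$.

They join end to end. We close the loop along the diagonal $s=t$. The integral over this last segment is antisymmetric in $(\zeta,\zeta')$, so it has mean zero.

*The sign of the loop.* Use the coordinates $(r,t)$, where $r=s-t$. Let $\Psi(r,t)$ be a primitive of $\rho$ in $t$ at fixed $r$. By (2.5), $\Psi$ is nondecreasing in $t$, and $\oint\vartheta=\oint\Psi\,dr$.

Along paths 1 and 2, $r$ increases from $0$, and it reaches $\zeta$ already on path 1. Along path 3, it returns to $0$, with $t=\zeta+m-r$.

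On the outward part with $r\ge\zeta$, we have $s\ge\zeta+m$, that is, $t\ge\zeta+m-r$. Hence these values of $r$ contribute a nonnegative amount, and

$$\oint\vartheta\ge\int_0^\zeta\big[\Psi(r,m+\zeta')-\Psi(r,m+\zeta-r)\big]\,dr.$$

By (1.1), the law of $\zeta-r$ given $\zeta>r$ is stochastically smaller than that of $\zeta'$. The right side therefore has nonnegative mean. Thus every term of (3.4) is nonnegative. □

## 4. Inserting a site into an antidiagonal.

Let $\beta=\infty$ and $\mathbf d=(1,-1)$, and write $I_x(v)=L(0,v)-L(x\mathbf d,v)$.

LEMMA 4.1. *Let $x\ge1$ and $v\ge(x,1)$, and let $\Phi$ be a test function. There is a random variable $\varphi_v$, lying between $\Phi'(I_x(v))$ and $\Phi'(I_x(v+\mathbf d))$, such that*

$$\mathbb E\Phi(I_x(v))-\mathbb E\Phi(I_{x-1}(v))\ge\mathbb E\big[\varphi_v\,\big(L(x\mathbf d,v+\mathbf d)-L(x\mathbf d,v)\big)\big]. \tag{4.1}$$

PROOF. Index each antidiagonal by the first coordinate. The profile of passage times on one antidiagonal is obtained from the profile $u$ on the next as $w+\mathcal Mu$. Here $(\mathcal Mu)_i=u_i\vee u_{i+1}$, and $w$ is a layer of weights. We examine the two operations separately. All functionals below depend on finitely many coordinates, so all sums over $z$ are finite.

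*The maximum does not change the integral.* Let $\bar u=\mathcal Mu$. Along $\mathcal M\Gamma_z(u)$, positions $z-1$ and $z$ hold $u_z\vee t$ and $t\vee u_{z+1}$. Positions $i<z-1$ hold $\bar u_{i+1}$, and positions $i>z$ hold $\bar u_i$.

This path is the move from $u_z$ to $\bar u_z$ on $\ell_{z-1}(\bar u)$, followed by the move from $\bar u_z$ to $u_{z+1}$ on $\ell_z(\bar u)$. One of the two moves is trivial, according to which of $u_z,u_{z+1}$ is larger. After summing over $z$, the moves on $\ell_z(\bar u)$ are $\bar u_z\to u_{z+1}\to\bar u_{z+1}$. Consequently,

$$\int_{\mathcal M\Gamma(u)}\vartheta=\int_{\Gamma(\mathcal Mu)}\vartheta. \tag{4.2}$$

*The weights change its mean in one direction.* Now let $\bar u=w+u$, with $w$ independent of $(u,\vartheta)$. Resample $w$ on the $z$th segment as in (3.2). Then $w+\Gamma_z(u)$ becomes the move from $\hat w+u_z$ to $\hat w+u_{z+1}$ on $\ell_z(\bar u)$.

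Subtract $\Gamma(\bar u)$ and regroup. For each $z$, there remain the move $\bar u_z\to\hat w+u_z$ on $\ell_{z-1}(\bar u)$ and the move $\hat w+u_z\to\bar u_z$ on $\ell_z(\bar u)$. Both lie in a sheet at $z$ that does not depend on $(w_z,\hat w)$.

Realize $(\hat w,w_z)$ as $(\zeta,\zeta')$ in the first move and as $(\zeta',\zeta)$ in the second. Up to translation by $(u_z,u_z)$, we obtain the path

$$(\zeta',\zeta')\to(\zeta,\zeta')\to(\zeta,\zeta).$$

Closing it along the diagonal adds an integral of mean zero. The resulting triangle is counterclockwise, whichever of $\zeta,\zeta'$ is larger. By (2.5),

$$\mathbb E\int_{w+\Gamma(u)}\vartheta\le\mathbb E\int_{\Gamma(w+u)}\vartheta. \tag{4.3}$$

*The two ends.* On the antidiagonal through $v$, take the terminal profile equal to $0$ at $v+\mathbf d$ and to $-M$ elsewhere. Apply (4.2) and (4.3) to every layer, with starting points $0$ and $x\mathbf d$. This shows that the mean integral at the initial antidiagonal is at least the mean integral at the terminal one.

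Let $M\to\infty$, using dominated convergence. By (2.4) and translation by $-\mathbf d$, the initial mean tends to the left side of (4.1).

Along the terminal path, the reward at $v$ first rises to $0$, and then the reward at $v+\mathbf d$ falls to $-\infty$. Thus $T$ moves monotonically from $L(x\mathbf d,v+\mathbf d)$ to $L(x\mathbf d,v)$. Meanwhile $S-T$ stays between $I_x(v)$ and $I_x(v+\mathbf d)$. This gives the right side of (4.1). □

## 5. Proof of the key propositions.

We first record some consequences of (2.3). The endpoint of the polymer is stochastically increasing in its starting point. Hence $B_n^\lambda(x)$ is nondecreasing in $\lambda$, and

$$\mathbb E|B_n^\mu(x)-B_n^\lambda(x)|=|\mu-\lambda|x. \tag{5.1}$$

Next, let $n\le N$ and $0\le x\le y$. Decompose $G_N^\mu$ according to $Y_n$ and apply (2.3). If the polymer of $G_N^\mu(0)$ has $Y_n\ge y$ with probability at least $1/2$, we obtain

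$$L_n(0,y)-L_n(x,y)\ge B_N^\mu(x)-\beta^{-1}\log2. \tag{5.2}$$

If the polymer of $G_N^\mu(x)$ has $Y_n\le y$ with probability at least $1/2$, we obtain

$$L_n(0,y)-L_n(x,y)\le B_N^\mu(x)+\beta^{-1}\log2. \tag{5.3}$$

For $\beta=\infty$, one geodesic with the stated property suffices.

PROOF OF PROPOSITION 2.1. Let $\beta<\infty$. The rewards in Lemma 3.1 are lowered from left to right, so the stochastic order of the endpoints gives $\tilde S\ge\tilde T$. Hence

$$\mathbb E(\Phi-\lambda\Phi')(B(x))\le\mathbb E\Phi(B(x-1)).$$

For a test function $\psi$, take $\Phi(t)=\mathbb E\psi(t+\lambda\Sigma_1)$. Then $\Phi-\lambda\Phi'=\psi$, so

$$\mathbb E\psi(B(x))\le\mathbb E\psi(B(x-1)+\lambda\Sigma_1).$$

Induction on $x$ proves the claim for test functions. General convex $\psi$ follow by approximation, and the case $\beta=\infty$ follows by taking a limit. □

In particular, $\|\bar B(x)\|_q\le C\sqrt x$ for every $q$, uniformly in $n$. Since the increments are stationary, dyadic chaining gives

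$$\Big\|\max_{x\le k}|\bar B(x)|\Big\|_q\le C\sqrt k,\qquad \Big\|\sup_{x\ge0}\big(|\bar B(x)|-\varepsilon x\big)\Big\|_q\le\frac C\varepsilon. \tag{5.4}$$

For the second bound, split at the points $2^j\varepsilon^{-2}$, and use the first bound together with $(s-t)_+\le s^4/t^3$.

For an integer $y_0$, define

$$R(\lambda)=\max_\pm\big(G_n^{\lambda\pm\delta}\pm\delta y_0\big)-G_n^\lambda.$$

It is nonnegative, because $G_n^\lambda$ is convex in $\lambda$.

LEMMA 5.1. *In the setting of Proposition 2.2, for every integer $y_0$,*

$$\|G_n^\lambda-np(\lambda)\|_q\le C\Big(\delta^{-1}+\sqrt{\|R(\lambda)\|_{q-1}/\delta}\Big).$$

*Moreover, $\mathbb EG_n^\lambda\le np(\lambda)$.*

PROOF. *Fluctuation around the mean.* Let $\beta<\infty$, and write $R=R(\lambda)$. Subtract from (3.1) the mean of the identity

$$\Phi(B(x))-\Phi(B(x)-\lambda)=\int\Phi'(B(x)-\lambda+\tilde T)\,d\tilde T.$$

With $\chi_x=\int(\lambda-\tilde S)\,d\tilde T$, this gives

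$$\mathbb E\Phi(B(x)-\lambda)-\mathbb E\Phi(B(x-1))\le\mathbb E\Big[\chi_x\sup_{|t|\le\lambda}\Phi''(B(x)+t)\Big].$$

By truncating $\Phi''$, we may take $\Phi(t)=|t-\lambda(x-1)|^q$. Sum over $x$ and apply Hölder's inequality. We find that $m=\max_{x\le k}\|\bar B(x)\|_q$ satisfies

$$m^q\le C(1+m)^{q-2}\sum_{x\ge1}\|\chi_x\|_{q/2}. \tag{5.5}$$

Let $P_x$ be the polymer measure of $G_n^\lambda(x)$, and let $R_x$ be $R$ evaluated in the environment translated by $x$. Put $r=y_0+x/2$. The exponential Markov inequality gives

$$P_0(Y_n>r)\le e^{\beta(R-\delta x/2)},\qquad P_x(Y_n\le r)\le e^{\beta(R_x-\delta x/2)}.$$

Consider the moment when exactly the rewards at $y\le r$ have been lowered. At that moment,

$$\tilde T\le\lambda P_x(Y_n\le r),\qquad \lambda-\tilde S\le\lambda e^{\beta\lambda}P_0(Y_n>r).$$

The first bound is Jensen's inequality, and the second follows from $\log(1+t)\le t$. Splitting the integral $\chi_x\le\lambda^2$ at this moment yields

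$$\chi_x\le\lambda^2\big(\mathbb 1\{R+\lambda>\delta x/4\}+\mathbb 1\{R_x>\delta x/4\}+2e^{-\beta\delta x/4}\big).$$

Therefore the sum in (5.5) is at most $C(1+\|R\|_{q-1})/\delta$. For $q=2$ this is the tail formula for the mean. For $q>2$ it follows from Markov's inequality, since $q-1>q/2$.

By the ergodic theorem, the Cesàro means of $\bar B(x)$ converge to $G_n^\lambda-\mathbb EG_n^\lambda$. Thus

$$\|G_n^\lambda-\mathbb EG_n^\lambda\|_q^2\le C(1+\|R\|_{q-1})/\delta.$$

The constant stays bounded as $\beta\to\infty$, so this holds for $\beta=\infty$ as well.

*The mean.* For $N\ge n$, let $G'(y)$ be the point-to-line free energy from $(y,n+1)$ to row $N$. Set

$$b(y)=G'(y)-G'(y_0)+\lambda(y-y_0),$$

$$H=G_N^\lambda-G'(y_0)-\lambda y_0=\bigoplus_y\big(L_n(0,y)-\lambda y+b(y)\big). \tag{5.6}$$

The process $b$ is centered and independent of the first $n$ rows. Jensen's inequality gives

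$$\mathbb EG_N^\lambda-\mathbb EG_{N-n}^\lambda=\mathbb EH\ge\mathbb EG_n^\lambda.$$

Hence $\mathbb EG_n^\lambda\le np(\lambda)$. The same identity shows that the average of $\mathbb EH$ over $N=n,2n,\dots,kn$ tends to $np(\lambda)$.

By (5.4), applied on both sides of $y_0$,

$$|b(y)|\le W_\varepsilon+\varepsilon|y-y_0|\quad\text{for all }y,\qquad \|W_\varepsilon\|_q\le C/\varepsilon. \tag{5.7}$$

For $\varepsilon\le\delta$, convexity in the tilt now gives

$$H\le W_\varepsilon+G_n^\lambda+\varepsilon R/\delta+\beta^{-1}\log2.$$

Therefore $np(\lambda)-\mathbb EG_n^\lambda\le C/\varepsilon+\varepsilon\,\mathbb ER/\delta$. Choose $\varepsilon=\delta\wedge\sqrt{\delta/\mathbb ER}$. □

PROOF OF PROPOSITION 2.2. Write $\sigma_q(\mu)=\|G_n^\mu-np(\mu)\|_q$, and take $y_0=\lfloor an\rfloor$. Since $0\le f(\pm\delta)\le D(\lambda,\delta)$,

$$\|R(\lambda)\|_q\le\sigma_q(\lambda-\delta)+\sigma_q(\lambda)+\sigma_q(\lambda+\delta)+nD(\lambda,\delta)+\delta. \tag{5.8}$$

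*The case $q=2$.* Assume $[\lambda-2\delta,\lambda+2\delta]\subset\Lambda$. Put $A=nD(\lambda,2\delta)$ and $r=\mathbb ER(\lambda)$. The successive increments of the convex function $\mu\mapsto G_n^\mu+\mu y_0$ are nondecreasing. Therefore

$$R(\lambda\pm\delta)\le R(\lambda)+G_n^{\lambda+2\delta}+G_n^{\lambda-2\delta}-2G_n^\lambda.$$

Because $\mathbb EG_n^\mu\le np(\mu)$, this gives $\mathbb ER(\lambda\pm\delta)\le r+A+2\sigma_2(\lambda)$.

Apply Lemma 5.1 at $\lambda$ and at $\lambda\pm\delta$, with the same $y_0$, and insert the result in (5.8). We get

$$r\le C\Big(A+\delta^{-1}+\sqrt{(r+A+\delta^{-1})/\delta}\Big).$$

Thus $r\le C(A+\delta^{-1})$. Lemma 5.1 now gives (2.1) for $q=2$, with $2\delta$ in place of $\delta$.

*Higher moments.* We use induction on the integer $q$. Note that $D(\mu,\delta/2)\le D(\lambda,\delta)$ for $\mu\in\{\lambda,\lambda\pm\delta/2\}$. Define $R$ with step $\delta/2$. Then (5.8) and the induction hypothesis give

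$$\|R\|_{q-1}\le C(\delta^{-1}+nD(\lambda,\delta)).$$

Lemma 5.1 completes the induction.

*The path.* Let $R$ again have step $\delta$, and put $W=W_{\delta/2}$. By (5.7), the part of the sum (5.6) with $|y-y_0|\ge s$ is at most

$$G_n^\lambda+R+W+\beta^{-1}\log2-\delta s/2.$$

By (5.7) and the Cauchy–Schwarz inequality, the whole sum is at least $G_n^\lambda-R-W-\beta^{-1}\log2$. Thus the polymer of $G_N^\lambda$ gives the event $|Y_n-y_0|\ge s$ probability at most

$$4e^{\beta(2R+2W-\delta s/2)}.$$

For $\beta=\infty$, the same bounds show that every geodesic has $|Y_n-y_0|\le4(R+W)/\delta$. Now (2.2) follows from (2.1), (5.7) and (5.8), after halving $\delta$. □

For the rest of this section, $\beta=\infty$. We will use Proposition 2.2 in the following form. Let $-a\in\partial p(\lambda)$, and let $h\ne0$ be small. Let $X$ be the endpoint of the leftmost geodesic of $G_n^{\lambda+h}$, and put

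$$\sigma=|h|^{-1}+nf(2h),\qquad \bar G=G_n^{\lambda+h}-np(\lambda+h).$$

We have $D(\lambda+h,|h|)\le f(2h)$, and the slopes of $p$ at $\lambda+h$ differ from $-a$ by at most $f(2h)/|h|$. Hence

$$\mathbb E|\bar G|\le C\sqrt{\sigma/|h|},\qquad \mathbb E|X-an|\le C\sigma/|h|. \tag{5.9}$$

Moreover,

$$L_n(0,X)-\lambda X-np(\lambda)=\bar G+nf(h)+h(X-an). \tag{5.10}$$

It follows that

$$\mathbb E|L_n(0,X)-\lambda X-np(\lambda)|+\mathbb E|X-\lfloor an\rfloor|^{1/2}\le C\sigma. \tag{5.11}$$

PROOF OF PROPOSITION 2.3. Put $\nu=\lambda-p(\lambda)\neq0$, and fix a small $\varepsilon>0$. Since $\lambda$ is admissible, there is a nontrivial compact interval $\mathcal W\subset(0,\infty)$ on which all slopes of $\gamma$ lie in $(\lambda-\varepsilon,\lambda+\varepsilon)$. In the corresponding cone, $\nabla g=(\lambda,p(\lambda))+O(\varepsilon)$.

Let $V$ be independent of $\omega$ and uniform on

$$\{v\in\mathbb N^2:v_1/v_2\in\mathcal W,\ N/2\le|v|_1\le N\}.$$

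Set $I(u,u')=L(u,V)-L(u',V)$. In this proof, $o(1)$ denotes an error that vanishes when first $N\to\infty$ and then $\varepsilon\to0$, with all lattice points fixed.

Translating $V$ by a fixed vector changes its law by $O(1/N)$ in total variation. By Theorem A, therefore,

$$\mathbb EI(u,u')=(\lambda,p(\lambda))\cdot(u'-u)+o(1). \tag{5.12}$$

*Antidiagonal increments.* Sum (4.1) over the possible values of $V$ on one antidiagonal. By the crossing inequality, $I_x(v)$ is monotone in $v$. Thus $\varphi_v$ is monotone and bounded.

Summation by parts and Theorem A allow us to replace $L(x\mathbf d,\cdot)$ by $g$, with an error of smaller order than $N$. The increments of $g$ along the antidiagonal are $\nu+O(\varepsilon)$. Also, $\sum_v|\varphi_v-\Phi'(I_x(v))|$ is bounded. After averaging over the antidiagonals, we get

$$\mathbb E(\Phi-\nu\Phi')(I_x(V))\ge\mathbb E\Phi(I_{x-1}(V))-o(1).$$

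Now use induction as in the proof of Proposition 2.1. The argument applies to any fixed base point $u$. For every Lipschitz convex $\psi$, it gives

$$\mathbb E\psi(I(u,u+x\mathbf d))\ge\mathbb E\psi(\nu\Sigma_x)-o(1). \tag{5.13}$$

*Horizontal increments.* We claim that

$$\mathbb E\big|I((0,1),(k,1))-B_N^\lambda(k)\big|=o(1). \tag{5.14}$$

Choose $\mu\in(\lambda-2\varepsilon,\lambda-\varepsilon)$ at which $p$ is differentiable. Then $-p'(\mu)\ge\max\mathcal W$. By (2.2), the geodesics of $G_N^\mu$ satisfy $Y_{V_2}\ge V_1$ with probability tending to one.

On that event, (5.2) gives $I((0,1),(k,1))\ge B_N^\mu(k)$. On its complement, we still have $I((0,1),(k,1))\ge0$. By (5.1) and Proposition 2.1, the negative part of the difference in (5.14) has mean $o(1)$. By (5.12), so does the difference itself. This proves (5.14). The same statement holds for every fixed horizontal pair of points.

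*Increments along the direction of the geodesic.* Let $a=-p'(\lambda+)$, so that $f(h)/h\to0$ as $h\downarrow0$. Let $y=\lfloor ax\rfloor$. Take $X$ and $\sigma$ as in (5.11), with $n=x$ and $h>0$. Concatenating paths gives

$$I((0,1),(y,x+1))\ge L_x(0,X)+I((X,x+1),(y,x+1)).$$

We use this on $\{X\le M\}$. On the complement we use that the left side is nonnegative, and we let $M\to\infty$ last.

The variable $X$ is independent of $V$ and of the rows above $x$. By (5.14) and Proposition 2.1, the last increment differs from $\lambda(y-X)$ by at most $C\,\mathbb E|X-y|^{1/2}+o(1)$ in $L^1$. Thus (5.11) bounds the mean of the negative part of $I((0,1),(y,x+1))-\lambda y-xp(\lambda)$ by $C\sigma+o(1)$. Together with (5.12), this gives

$$\mathbb E\big|I((0,1),(y,x+1))-\lambda y-xp(\lambda)\big|\le C\sigma+o(1). \tag{5.15}$$

*Conclusion.* We have $(x+y,1)=(y,x+1)+x\mathbf d$. Combining (5.13)–(5.15), we obtain, for every $K$,

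$$\liminf_{N\to\infty}\mathbb E\big(\pm\bar B_N^\lambda(x+y)-K\sqrt x\big)_+\ge\mathbb E\big(\pm\nu(\Sigma_x-x)-K\sqrt x\big)_+-C\sigma.$$

Let $h\sqrt x\to\infty$ sufficiently slowly as $x\to\infty$. Then $\sigma/\sqrt x\to0$. By the central limit theorem, the right side is at least $c_K\sqrt x$ for large $x$.

The integers $x+\lfloor ax\rfloor$ have bounded gaps, and $\|\bar B_N^\lambda(k)\|_2\le\lambda\sqrt k$. The proposition now follows from the Cauchy–Schwarz inequality. □

PROOF OF PROPOSITION 2.4. We may assume $f(\delta)>0$. For a large constant $A$, choose $n$ with

$$A\le n|\delta|f(\delta)\le2A.$$

Consider $H$ in (5.6), with $y_0=\lfloor an\rfloor$. There are arbitrarily large $N$ for which $\mathbb EH\le np(\lambda)+1$, and we use only these. We estimate $\mathbb E(H-np(\lambda))_+$ in two ways.

*Upper bound.* Insert into (5.6) the endpoint $X$ that corresponds to $h=-K\delta/2$. It is independent of $b$. By (5.11) and Proposition 2.1, $\mathbb E(H-np(\lambda))_-\le C\sigma$. Our choice of $N$ then gives

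$$|\delta|\,\mathbb E(H-np(\lambda))_+\le C\Big(\frac1K+A\frac{f(-K\delta)}{f(\delta)}+|\delta|\Big). \tag{5.16}$$

*Lower bound.* Now take $h=\delta$. The assumption $f(2\delta)\le C_0f(\delta)$ and (5.9) give $\mathbb E|\bar G|\le C\sqrt A/|\delta|$, whereas $nf(\delta)\ge A/|\delta|$. We can therefore fix $A$ and then $K_1$, depending on $C_0$, so that with probability at least $1/2$,

$$\bar G+nf(\delta)\ge4/|\delta|,\qquad |X-y_0|\le K_1^2/\delta^2.$$

This event depends only on the first $n$ rows. On it, (5.10) gives

$$H-np(\lambda)\ge3/|\delta|-K_1|X-y_0|^{1/2}+b(X).$$

Condition on those rows, and let $N$ be large. If $|X-y_0|\ge x_0$, then Proposition 2.3 shows that $b(X)\ge K_1|X-y_0|^{1/2}$ with probability at least $c$. If $|X-y_0|<x_0$ and $\delta$ is small, then by Chebyshev's inequality the last two terms add up to at least $-1/|\delta|$ with probability at least $1/2$.

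Hence the left side of (5.16) is bounded below by a positive constant that does not depend on $K$ or $\delta$. Taking $K$ large and then $\delta$ small proves the claim. □

## 6. Proof of main results.

We start with a choice of neighboring tilts. Let $a$ be regular, with tilt $\lambda$, so that $f(h)\asymp h^2$. For all small $h>0$, there are $\mu_\pm\in\lambda\pm[h,2h]$ such that

$$D(\mu_\pm,\delta)\le C\delta^2\quad\text{for all }\delta\le\delta_0,\qquad ch\le\mp(a_\pm-a)\le Ch, \tag{6.1}$$

where $a_\pm=-p'(\mu_\pm)$. The constants do not depend on $h$.

Indeed, the measure $p''$ gives mass at most $Ch$ to $[\lambda-3h,\lambda+3h]$. The Hardy–Littlewood maximal inequality therefore provides $\mu_\pm$ satisfying the first bound for all $\delta\le h$. The range $\delta>h$ and the bounds on $a_\pm$ follow from $f(h)\asymp h^2$ and convexity.

We will take $h=sn^{-1/3}$ with $s_0\le s\le cn^{1/3}$, and $y_0=\lfloor an\rfloor$. By Proposition 2.2, the polymers with tilts $\mu_\pm$ satisfy

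$$\|G_m^{\mu_\pm}-mp(\mu_\pm)\|_q\le Cm^{1/3},\qquad \|Y_m-a_\pm m\|_q\le Cm^{2/3}, \tag{6.2}$$

for all $m$ and all lengths $N\ge m$.

PROOF OF THEOREM 1.3. *Part (i):* The convex function $p$ is twice differentiable almost everywhere. At such a point, $D(\lambda,\delta)\le C\delta^2$. Apply Proposition 2.2 with $\delta=cn^{-1/3}$.

*Part (ii):* We have $L_n\le G_n^\lambda+\lambda y_0$ and $p(\lambda)+\lambda a=\gamma(a)$. Thus (2.1) controls the upper tail.

For the lower tail, consider the backward free energy

$$\tilde G=\bigoplus_{x\le y_0}\big(L_n(x,y_0)-\mu_+(y_0-x)\big).$$

It has the law of $G_n^{\mu_+}$. Let $r=Csn^{2/3}$. By (5.4), (6.1) and (6.2), the following hold outside an event of probability $Cs^{-q}$.

- The polymer of $G_n^{\mu_-}$ ends at or to the right of $y_0$ with probability at least $1/2$.
- The polymer of $\tilde G$ starts in $[0,r]$ with probability at least $1/2$.
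- Both $|\tilde G-np(\mu_+)|$ and $\max_{x\le r}|\bar B_n^{\mu_-}(x)|$ are at most $s^2n^{1/3}$.

Apply (5.2) at the point $x\in[0,r]$ that contributes most to $\tilde G$. This yields

$$L_n\ge\tilde G+\mu_+y_0-(\mu_+-\mu_-)r-s^2n^{1/3}-C\log n\ge n\gamma(a)-Cs^2n^{1/3}.$$

The last step uses $p(\mu_+)+\mu_+a\ge\gamma(a)$. The exponent $q$ is arbitrary, $s$ ranges up to $cn^{1/3}$, and $L_n\ge0$. The moment bounds follow. □

PROOF OF THEOREM 1.2. *Part (i):* We first show that $p$ is differentiable at every $\lambda\neq\lambda_*$. A corner of $p$ at $\lambda$ corresponds to a segment of $\gamma$ with slope $\lambda$, so $\lambda$ would be admissible. With $a=-p'(\lambda-)$, we would have $f(\delta)\sim c\delta$ and $f(-\delta)=o(\delta)$ as $\delta\downarrow0$. This contradicts Proposition 2.4.

Now take $a_1<a_2$ with $[a_1,a_2]\subset(0,\infty)\setminus\mathcal C$. Put $\lambda_1=\gamma'(a_1+)$ and $\lambda_2=\gamma'(a_2-)$. Then $\lambda_*\notin[\lambda_2,\lambda_1]$. By the previous paragraph, $p'$ is continuous on this interval and $p'(\lambda_i)=-a_i$. In particular, $\lambda_2<\lambda_1$.

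Let $\kappa=(a_2-a_1)/(\lambda_1-\lambda_2)$. The function $p'(\mu)-\kappa\mu$ takes equal values at the two ends, so it has an extremum at an interior point $\lambda$. Set $a=-p'(\lambda)\in[a_1,a_2]$. For small $|h|$, we then have

$$f(h)\ge\kappa h^2/2\ \text{ on one side of }0,\qquad f(h)\le\kappa h^2/2\ \text{ on the other}.$$

Since $p$ is not affine near $\lambda$, this tilt is admissible.

Suppose that $f(h)/h^2$ were unbounded on the first side. Its record values along a dyadic sequence give $\delta\to0$ with $f(2\delta)\le4f(\delta)$ and $f(\delta)/\delta^2\to\infty$. But then Proposition 2.4 implies $\varepsilon f(\delta)\le f(-K\delta)\le C\delta^2$, a contradiction.

Thus $f(h)\asymp h^2$ on the first side. Proposition 2.4 now applies to every small $\delta$ on that side, and gives $f(h)\ge ch^2$ on the other. Hence $a$ is regular.

*Part (ii):* The upper bound is Theorem 1.3(ii). For the lower bound, let $1\le x\le\varepsilon n^{2/3}$ and $N\ge n$. By (5.2), (5.3), (6.1) and (6.2), outside an event of probability $C/s$,

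$$B_N^{\mu_-}(x)\le L_n(0,y_0)-L_n(x,y_0)\le B_N^{\mu_+}(x).$$

The increment $B_N^\lambda(x)$ lies between the same bounds. By (5.1), their difference has mean at most $4s\sqrt{\varepsilon x}$. Given $\eta>0$, choose $s$ large and then $\varepsilon$ small. For large $n$, we obtain

$$\mathbb P\big(|L_n(0,y_0)-L_n(x,y_0)-B_N^\lambda(x)|>\eta\sqrt x\big)\le\eta. \tag{6.3}$$

Let $m=\lfloor n/2\rfloor$ and $x\le\varepsilon m^{2/3}$. Apply (6.3) with $m$ in place of $n$, once with length $m$ and once with length $N$. This gives

$$\mathbb P\big(|B_m^\lambda(x)-B_N^\lambda(x)|>2\eta\sqrt x\big)\le2\eta. \tag{6.4}$$

Let $L_n'=L_n(x,y_0+x)$, which has the law of $L_n$. Then

$$L_n-L_n'=\big[L_n(0,y_0)-L_n(x,y_0)\big]-\big[L_n(x,y_0+x)-L_n(x,y_0)\big].$$

The reflection $(i,j)\mapsto(y_0+x-i,n+1-j)$ exchanges the two brackets. Let $B'$ be $B_m^\lambda(x)$ evaluated in the reflected environment. It depends on the last $m$ rows, so it is independent of $B_m^\lambda(x)$. By (6.3) and (6.4),

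$$\mathbb P\big(|L_n-L_n'-(B_m^\lambda(x)-B')|>6\eta\sqrt x\big)\le6\eta. \tag{6.5}$$

The tilt $\lambda$ is admissible. Let $c_1$ be the constant of Proposition 2.3 for $K=1$. Choose $\eta$ small compared with $c_1^2$, and take $x=\lfloor\varepsilon m^{2/3}\rfloor$. Letting $N\to\infty$ in (6.4) gives

$$\mathbb P\big(\pm\bar B_m^\lambda(x)\ge\sqrt x/2\big)\ge c_1/2.$$

By (6.5) and independence, $\mathbb P(L_n-L_n'\ge\sqrt x/2)\ge c_1^2/8$. Hence there is $c_2>0$ such that

$$\inf_t\mathbb P\big(|L_n-t|\ge c_2n^{1/3}\big)\ge c_2. \tag{6.6}$$

*Part (iii), upper bound:* We first extend (6.2) to all rows simultaneously. Fix one of the tilts $\mu_\pm$, with direction $a'$, and use the target row $n$.

Let $\ell\le n$ be a power of two, and let $m\le n-\ell$ be a multiple of $\ell$. Take starting points in row $m+1$ with spacing $\lceil\ell^{2/3}\rceil$, within distance $2sn^{2/3}$ of $a'm$. Call such a point bad if, for one of its geodesics, the displacement over the next $\ell$ rows differs from $a'\ell$ by more than $cs(\ell n)^{1/3}$.

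For each $\ell$, there are at most $Cs(n/\ell)^{5/3}$ points. By (6.2), each is bad with probability at most $Cs^{-q}(\ell/n)^{q/3}$. For $q>5$, there is therefore no bad point outside an event of probability $Cs^{1-q}$.

Every geodesic that starts between two grid points stays between their extreme geodesics. So, if there is no bad point, we may add the displacement errors along the binary expansion of any row index. For $c$ small, this gives

$$\max_{m\le n}|Y_m-a'm|\le sn^{2/3}$$

for all geodesics from $(0,1)$.

Outside an event of probability $Cs^{-q}$, the geodesics of $G_n^{\mu_+}$ end to the left of $y_0$, and those of $G_n^{\mu_-}$ end to its right. Every geodesic of $L_n$ then lies between the leftmost of the former and the rightmost of the latter. Together with (6.1), this gives $\operatorname{dev}\le Csn^{2/3}$ with probability at least $1-Cs^{1-q}$. Since $q$ is arbitrary and $\operatorname{dev}\le Cn$, the moment bounds follow.

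*Part (iii), lower bound:* Apply (6.5) with $\eta=c_2/24$ and $x=\lfloor\varepsilon'n^{2/3}\rfloor$. If $\varepsilon'$ is small, Proposition 2.1 gives

$$\mathbb P\big(|L_n-L_n'|<c_2n^{1/3}\big)\ge1-c_2/2.$$

Let $L_n^\circ$ be the passage time restricted to paths with $\operatorname{dev}<x/2$, and put $\theta=\mathbb P(L_n^\circ\ne L_n)$. The variable $L_n^\circ$ and its translate by $(x,0)$ depend on disjoint strips, so they are independent. They differ by less than $c_2n^{1/3}$ with probability at least $1-c_2/2-2\theta$.

Conditioning on the translate, we find $t$ such that

$$\mathbb P\big(|L_n-t|<c_2n^{1/3}\big)\ge1-c_2/2-3\theta.$$

By (6.6), $\theta\ge c_2/6$. On the event $L_n^\circ\ne L_n$, every geodesic has $\operatorname{dev}\ge x/2$. □
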